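# Positive-proportion non-vanishing of central $L$-values for Maass forms on $\mathrm{SL}_n(\mathbb Z)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ we prove that a positive proportion of Hecke–Maass cusp forms for $\mathrm{SL}_n(\mathbb Z)$ have $L(\frac12,\pi)\ne0$. We also prove that the proportion vanishing to order at least $r$ decays exponentially in $r$. The results are unconditional, and forms are counted without harmonic weights.

## 1. Introduction

Fix $n\ge 3$. Put $\mathfrak a=\{t\in\mathbb R^n:\sum t_j=0\}$ and $W=S_n$. Let $\mathcal R\subset\mathfrak a$ be a non-empty, bounded, open, $W$-invariant set with piecewise $C^2$ boundary, for example the unit ball.

Let $\mathcal F(T)$ be the set of everywhere unramified cuspidal automorphic representations of $\mathrm{PGL}_n/\mathbb Q$ with spectral parameter in $T\mathcal R$. For odd $n$ these correspond to all Hecke–Maass cusp forms for $\mathrm{SL}_n(\mathbb Z)$ in that range. For even $n$ they correspond to the even forms, which are asymptotically half of all forms [MT]. Let $L(s,\pi)$ be the standard $L$-function.

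**Theorem 1.** There is $c_n>0$, depending only on $n$, such that
$$\liminf_{T\to\infty}\frac{\#\{\pi\in\mathcal F(T):L(\frac12,\pi)\neq0\}}{\#\mathcal F(T)}\ge c_n .$$

**Theorem 2.** There are $a_n,C_n>0$, depending only on $n$, such that for every $r\ge1$
$$\limsup_{T\to\infty}\frac{\#\{\pi\in\mathcal F(T):\operatorname{ord}_{s=1/2}L(s,\pi)\ge r\}}{\#\mathcal F(T)}\le C_ne^{-a_nr}.$$

We do not compute the constants.

### Previous results

- For $n=2$, Liu [Liu] proved a positive proportion, even in short intervals. Balkanova, Huang and Södergren [BHS] obtained 25% of the even forms.
- For $n=3$, Huang, Liu and Xu [HLX] proved a positive proportion with the harmonic weights $L(1,\pi,\mathrm{Ad})^{-1}$ of the Kuznetsov formula. Wang and Wang [WW] obtained harmonic proportion $\frac12-o(1)$ in the prime level aspect, and they discuss the obstacle to removing the weights.
- For general $n$, Tsuzuki [Ts] proved non-vanishing for infinitely many forms of growing level. Blomer and Thorner [BT] bounded the average order of vanishing for level one and analytic conductor at most $Q$. Their bound is $O(\log Q/\log\log Q)$, or $O(\log\log Q)$ with harmonic weights.

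To my knowledge, Theorem 1 is the first positive-proportion result for these families when $n\ge4$, with or without weights, and the first unweighted one when $n=3$. Theorem 2 is a higher-rank counterpart of a theorem of Heath-Brown and Michel [HM] for weight 2 newforms. It neither implies nor follows from the bounds in [BT].

### Method

As in [Liu], following Selberg and Iwaniec–Sarnak [IS], we use a short mollifier to make a first and a second spectral moment comparable. In place of the Kuznetsov formula, we regard the mollified $L$-value as an operator on $L^2(\mathrm{PGL}_n(\mathbb Z)\backslash \mathrm{PGL}_n(\mathbb R)/\mathrm{PO}(n))$ and compress it to a compact set. The two moments become a trace and a Hilbert–Schmidt norm. Cauchy–Schwarz becomes the classical inequality
$$|\operatorname{tr}Z|^2\le \operatorname{rank}(Z)\,\|Z\|_{\rm HS}^2,$$
and the rank counts forms without weights.

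The off-diagonal terms involve pairs of integer matrices with entries slightly larger than $T^{1/2}$. Counting them is the main step (Proposition 3). Eisenstein series are removed by an operator of the kind introduced by Lindenstrauss and Venkatesh [LV].

**Notation.** Put $N=n^2$, $\kappa=\dim \mathrm O(n)=n(n-1)/2$ and $d=N-1-\kappa$. Implied constants may depend on $n$. A bound $O(T^{-\infty})$ means $O_M(T^{-M})$ for every $M$.

## 2. Counting integer matrices

For $g\in \mathrm{GL}_n(\mathbb R)$ put $g^1=|\det g|^{-1/n}g$. Define a linear map on real symmetric matrices by
$$\Delta_gQ=g^1Q(g^1)^{\top}-Q .$$
Fix $C\ge1$ and a compact set $\mathcal Q$ of positive definite matrices. Constants in this section may depend on both. For $0<\varepsilon<1$ and $H\ge1$ put
$$V(g)=\operatorname{vol}\{Q\in\mathcal Q:\|\Delta_gQ\|\le C\varepsilon\},\qquad \mathcal M(H)=\{A\in M_n(\mathbb Z):\|A\|\le CH,\ |\det A|\ge H^n\}.$$

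**Proposition 3.** Let $\eta=1/(20N^2)$ and $1\le H'\le H\le\varepsilon^{-1/2-\eta}$. Then
$$\sum V(AB^{-1})\ll (HH')^{N/2}\varepsilon^{\eta}.$$
The sum is over $A\in\mathcal M(H)$ and $B\in\mathcal M(H')$ such that $g=AB^{-1}$ is not scalar and $\operatorname{tr}g^1\ge n-\frac12$.

*Proof.* We may assume $\varepsilon$ is small. Put $P=HH'$. Note that $g^1$ lies in a fixed compact set and $|\det g|^{1/n}\asymp H/H'$. We use three elementary facts, in which $x$ lies in a fixed compact subset of $\mathrm{GL}_n(\mathbb R)$.

**(A)** If $s_i$ are the singular values of $\Delta_g$, then $V(g)\ll\prod_i\min(1,\varepsilon/s_i)$.

**(B)** If $\|\Delta_g(xx^\top)\|\ll\rho$, then $x^{-1}g^1x=k+O(\rho)$ for some $k\in \mathrm O(n)$, by polar decomposition.

**(C)** Let $k\in \mathrm O(n)$ have $\operatorname{tr}k\ge n-1$, and put $m=\lfloor n/2\rfloor$. Then $k\in\mathrm{SO}(n)$, with rotation angles $\pi/3\ge\theta_1\ge\dots\ge\theta_m\ge0$. List $\pm\theta_1,\dots,\pm\theta_m$, and $0$ if $n$ is odd, as $\phi_1,\dots,\phi_n$. The normal operator $\Delta_k$ has singular values
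$$|e^{i(\phi_a+\phi_b)}-1|\asymp|\phi_a+\phi_b|\qquad(a\le b).$$
If $x^{-1}g^1x=k+O(\rho)$, then $\Delta_g$ is boundedly conjugate to $\Delta_k+O(\rho)$. So the ordered singular values satisfy $s_i(\Delta_k)\ll s_i(\Delta_g)+\rho$.

**Step 1: pairs with $\|g^1-I\|\le C_1/H$.** Here $C_1$ is a large constant chosen in Step 2. Consider the pairs with $\|g^1-I\|\asymp\Theta$, for dyadic $\Theta\ll1/H$.

If $V(g)>0$ and $\Theta/\varepsilon$ is large, then (B) gives $k$ with $\operatorname{tr} k\ge n-1$ and $\theta_1\asymp\Theta$. The angles $\pm2\theta_1$ give two singular values $\gg\Theta$. So $V(g)\ll(\varepsilon/\Theta)^2$ in all cases.

We have $A=\tau B+O(\Theta H)$ for a scalar $\tau$. Let $b_1$ be an entry of $B$ of largest modulus, and let $a_1$ be the corresponding entry of $A$. There are $O(P)$ choices for $(a_1,b_1)$. Every other pair of corresponding entries satisfies
$$a_ib_1-a_1b_i\ll\Theta P .$$
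These integers are multiples of $q=\gcd(a_1,b_1)$. They do not all vanish, since $g$ is not scalar, so $q\ll\Theta P$. Each therefore takes $O(\Theta P/q)$ values. Each value determines $b_i$ modulo $b_1/q$, and so arises from $O(q)$ pairs $(a_i,b_i)$.

There are thus $O(P(\Theta P)^{N-1})$ pairs $(A,B)$. Summing over $\Theta$, the contribution is
$$\ll P^NH^{3-N}\varepsilon^2\le P^{N/2}H^3\varepsilon^2\le P^{N/2}\varepsilon^{1/2-3\eta}.$$

**Step 2: changing the scale.** Let $\mathcal S$ be any set of remaining pairs with $V(g)>0$, and let $\varepsilon\le\rho\le1/H$. Fix a compact neighbourhood $\mathcal Q'$ of $\mathcal Q$ in the positive definite cone. The set
$$\mathcal Q'_g=\{Q\in\mathcal Q':\|\Delta_gQ\|\le2C\rho\}$$
contains a box with sides $\gg\min(1,\rho/s_i)$ around any point counted by $V(g)$. By (A),
$$V(g)\ll(\varepsilon/\rho)^{\#\{i:\,s_i\ge\rho\}}\operatorname{vol}\mathcal Q'_g. \tag{1}$$

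Let $Q\in\mathcal Q'_g$ and $x=Q^{1/2}$. By (B), for a suitable $C_2$ the set of $(\tau,k)\in\mathbb R_{>0}\times \mathrm O(n)$ with
$$\big|\tau|\det g|^{-1/n}-1\big|\le\rho,\qquad\|x^{-1}g^1x-k\|\le C_2\rho \tag{2}$$
has Haar measure $\gg\rho^{\kappa+1}$. On this set $\|g-\tau xkx^{-1}\|\le C_4\rho H/H'$ for a constant $C_4$. For $k$ as in (C) put
$$j(k)=\#\{a\le b:|\phi_a+\phi_b|>2C_3\rho\},\qquad v(k)=\#\{i:\theta_i>C_3\rho\}.$$
Choose first $C_3$ and then $C_1$ large. Since $C_1\rho<\|g^1-I\|\ll1$, every $k$ in (2) has $\operatorname{tr}k\ge n-1$ and $v(k)\ge1$. By (C), the exponent in (1) is at least $j(k)$.

We have $2\le j(k)\le N$. If $v(k)=1$, only pairs involving $\pm\theta_1$ can be counted, and $\theta_1+(-\theta_1)$ is not. So $j(k)\le2n-2$ in that case.

Weyl's integration formula for $\mathrm{SO}(n)$ has density proportional to $\prod_\alpha|e^{i\alpha}-1|$, taken over the $\kappa-m$ roots. The roots are the sums $\phi_a+\phi_b$ with $a<b$, other than the $m$ sums $\theta_i+(-\theta_i)$. If $j(k)=j$ and $v(k)=v$, exactly $j-2v$ roots exceed $2C_3\rho$ in modulus, and $m-v$ angles are $O(\rho)$. Such $k$ therefore have measure
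$$\ll\rho^{\kappa-m-j+2v}\rho^{m-v}=\rho^{\kappa-j+v}.$$

Now define
$$n_\rho(g_0)=\#\{(A,B)\in\mathcal S:\|AB^{-1}-g_0\|\le C_4\rho H/H'\},\qquad I_\rho=\sup_{x,k}\int_{\tau\asymp H/H'}n_\rho(\tau xkx^{-1})\frac{d\tau}\tau .$$
Average (1) over the set (2), and move the sum over $\mathcal S$ inside the integrals. The $k$ with given $(j,v)$ contribute $O(I_\rho\,\rho^{v-1}(\varepsilon/\rho^2)^j)$. Hence
$$\sum_{\mathcal S}V(g)\ll I_\rho\Big(\max_{2\le j\le2n-2}(\varepsilon/\rho^2)^j+\rho\max_{2\le j\le N}(\varepsilon/\rho^2)^j\Big). \tag{3}$$

Corresponding columns $a,b$ of a pair counted by $n_\rho(g_0)$ satisfy
$$|b|\ll H',\qquad|a-g_0b|\ll\rho H. \tag{4}$$
In particular $n_{1/H}(g_0)\ll H'^N$. Put $\Lambda=\max(1,\varepsilon H^2)$, so that $\Lambda^N\le\varepsilon^{-1/(10N)}$. Then (3) with $\rho=1/H$ gives
$$\sum_{\mathcal S}V(g)\ll H'^N\varepsilon H^2\Lambda^N\le P^{N/2}\,\varepsilon P\,\Lambda^N.$$
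This proves the proposition if $H'<\varepsilon^{-1/4}$.

**Step 3: the range $H'\ge\varepsilon^{-1/4}$.** Put $U=H'^{1/(N+1)}$. Call a remaining pair *major* if
$$\operatorname{dist}(g^\top s,\mathbb Z^n)\le(C_4+1)/H'\quad\text{for some }s\in\mathbb Z^n\text{ with }0<|s|\le U.$$
Otherwise call it *minor*.

Let $\mathcal S$ consist of the minor pairs, and take $\rho=1/(UH)\ge\varepsilon$. If $n_\rho(g_0)\ne0$, then $\operatorname{dist}(g_0^\top s,\mathbb Z^n)>1/H'$ for all $0<|s|\le U$. Choose a Schwartz function $\psi\ge0$ that is at least $1$ on a large ball, with $\hat\psi$ supported in the ball of radius $\frac12$. By Poisson summation, the number of solutions of (4) is at most
$$\sum_{a,b\in\mathbb Z^n}\psi(b/H')\psi(U(a-g_0b))=\Big(\frac{H'}U\Big)^n\sum_{s,s'\in\mathbb Z^n}\hat\psi(s/U)\,\hat\psi\big(H'(s'+g_0^\top s)\big).$$
Only $s=s'=0$ contributes. Hence $I_\rho\ll(H'/U)^N$, and by (3) the minor pairs contribute
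$$\ll H'^N\Lambda^N\big(U^{-(n-2)^2}+U^N/H\big)\ll H'^N\Lambda^NU^{-1}.$$
Here we used $n\ge3$.

Let $\mathcal S$ consist of the major pairs, and take $\rho=1/H$. If $n_\rho(\tau xkx^{-1})\neq0$, then $\operatorname{dist}(\tau y,\mathbb Z^n)\ll U/H'$ for one of the $O(U^n)$ vectors $y=(xkx^{-1})^\top s$ with $0<|s|\le U$. Each $y$ has a coordinate of size $\gg1$, and $H/H'\ge1$. So the admissible $\tau\asymp H/H'$ have total $d\tau/\tau$-measure $O(U^{n+1}/H')=O(1/U)$. Thus $I_\rho\ll H'^N/U$, and the major pairs also contribute $O(H'^N\Lambda^NU^{-1})$.

Finally $H'^N\le P^{N/2}$ and $\Lambda^NU^{-1}\le\varepsilon^{1/(4N+4)-1/(10N)}\le\varepsilon^\eta$. ∎

The first moment needs only a simpler count.

**Lemma 4.** The sum of $V(A)$ over non-scalar $A\in\mathcal M(H)$ is $\ll H^N\min\big(\varepsilon H^2,(\varepsilon+1/H)^d\big)$.

*Proof.* The map $Q\mapsto AQA^\top$ has a non-scalar integer matrix in the standard basis. Hence $\|\Delta_A\|\gg H^{-2}$, and (A) gives the first bound.

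For the second, put $\rho=\varepsilon+1/H$ and fix $Q=xx^\top$. By (B), each relevant $A$ is within $O(\varepsilon H)$ of $\{\tau xkx^{-1}:\tau\asymp H,\ k\in \mathrm O(n)\}$. This neighbourhood is covered by $O(\rho^{-\kappa-1})$ balls of radius $\rho H\geq1$. Each contains $O((\rho H)^N)$ integer matrices. ∎

## 3. Spectral preliminaries

Let $G=\mathrm{PGL}_n(\mathbb R)$, $G_{\mathbb Q}=\mathrm{PGL}_n(\mathbb Q)$, $\Gamma=\mathrm{PGL}_n(\mathbb Z)$, $K=\mathrm{PO}(n)$ and $X=\Gamma\backslash G/K$. Normalize Haar measure so that $\operatorname{vol}X=1$. The letters $\Omega,\Omega'$ denote compact subsets of $X$, independent of $T$. We write $1_\Omega$ for multiplication by the indicator function of $\Omega$.

### Standard facts

**The spectrum** [La, MW]. The space $L^2(X)$ is a direct integral over a spectrum $\Sigma$ of joint eigenfunctions. Each $\pi\in\Sigma$ has Satake parameters $\alpha_j(p)$ and a spectral parameter $t\in\mathfrak a_{\mathbb C}/W$. We have $\operatorname{Im}t\ll1$ and $\bar t\in Wt$. In particular $t$ is real if $\operatorname{Re}t$ has distinct coordinates.

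The parameters are those of an isobaric sum $\boxplus_i\,\sigma_i|\det|^{i\tau_i}$. The $\sigma_i$ are everywhere unramified and cuspidal, with trivial central character. There is one summand exactly when $\pi$ is cuspidal. A twist by $|\det|^{i\tau}$ adds $\tau$ to each $t_j$ and multiplies each $\alpha_j(p)$ by $p^{-i\tau}$. If $t$ is real, then so are the $\tau_i$.

**$L$-functions** [GJ, JS]. Write
$$L(s)=\prod_{p,j}(1-\alpha_j(p)p^{-s})^{-1}=\sum_m\frac{\lambda(m)}{m^s},\qquad \frac1{L(s)}=\sum_m\frac{\lambda^-(m)}{m^s}.$$
For real $t$ we have $|\alpha_j(p)|\le p^{1/2}$, and $L(s)\prod_j(s-1+it_j)$ is entire. With $\tilde L(s)=\overline{L(\bar s)}$ and $\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$, the functional equation is
$$L(\tfrac12+s)=\chi_t(s)\tilde L(\tfrac12-s),\qquad\chi_t(s)=\prod_j\frac{\Gamma_{\mathbb R}(\frac12-s-it_j)}{\Gamma_{\mathbb R}(\frac12+s+it_j)}.$$
By Phragmén–Lindelöf, the entire function above is polynomially bounded in $|s|+\|t\|$ in vertical strips.

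**Hecke operators** [Mac]. A bi-$\Gamma$-invariant function $c$ on $G_{\mathbb Q}$, supported on finitely many double cosets, acts by $f(x)\mapsto\sum_{\gamma\in\Gamma\backslash G_{\mathbb Q}}c(\gamma)f(\gamma x)$. Call its eigenvalue $\hat c$. Every symmetric Laurent polynomial in the $\alpha_j(p)$ is some $\hat c$. The conjugate of $\hat c$ corresponds to $\overline{c(\gamma^{-1})}$.

The eigenvalue $\lambda(m)$ corresponds to $m^{-(n-1)/2}$ times the indicator of the integer matrices with $|\det|=m$. For $j\le n$, $\lambda^-(p^j)$ corresponds to $(-1)^jp^{-j(n-j)/2}$ times the indicator of the double coset of $\operatorname{diag}(pI_j,I_{n-j})$.

The Plancherel measure $\mu_p$ is an absolutely continuous probability measure on the torus $\{|\alpha_j|=1,\ \prod\alpha_j=1\}$. Its density depends only on the ratios $\alpha_i/\alpha_j$. With $\mu_{\rm fin}=\prod_p\mu_p$,
$$c(1)=\int\hat c\,d\mu_{\rm fin},\qquad \sum_{\Gamma\backslash G_{\mathbb Q}}|c|^2=\int|\hat c|^2d\mu_{\rm fin}=:\|\hat c\|_2^2 .$$

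**The spherical transform** [He, Ch. IV]. Put $B_r=\{k_1e^Yk_2:k_i\in K,\ Y\in\mathfrak a,\ \|Y\|\le r\}$. The spherical transforms $\hat h$ of smooth bi-$K$-invariant functions supported in $B_r$ are exactly the Fourier transforms of smooth $W$-invariant functions supported in $\{\|Y\|\le r\}$.

We have $h(g)=\int_{\mathfrak a}\hat h(t)\varphi_t(g)\,d\mu_\infty(t)$ and $\|h\|_2^2=\int|\hat h|^2d\mu_\infty$. The density of $\mu_\infty$ is a constant times $\prod_{i<j}|t_i-t_j|\tanh(\frac\pi2|t_i-t_j|)$. The spherical functions satisfy $|\varphi_t|\le1$, and $\varphi_t(g)\to0$ as $\|t\|\to\infty$ for fixed $g\notin K$ [BP, Theorem 2].

**Weyl's law** [MT, Theorem 1.1]. We have $\#\mathcal F(T)\sim\mu_\infty(T\mathcal R)\asymp T^d$.

**The pre-trace formula.** A bounded measurable function $f$ on $\Sigma$ acts on $L^2(X)$ as a multiplier, again written $f$. The multiplier $\hat c\hat h$ has kernel $\sum_{\gamma\in G_{\mathbb Q}}c(\gamma)h(y^{-1}\gamma x)$. Define a positive measure $\nu_\Omega$ on $\Sigma$ by $\int|f|^2d\nu_\Omega=\|f1_\Omega\|_{\rm HS}^2$. Then $\operatorname{tr}(1_\Omega f1_\Omega)=\int f\,d\nu_\Omega$ for $\nu_\Omega$-integrable $f$, and
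$$\int\hat c\,\hat h\,d\nu_\Omega=\int_\Omega\sum_{\gamma\in G_{\mathbb Q}}c(\gamma)h(x^{-1}\gamma x)\,dx. \tag{5}$$
Taking $h$ to be the convolution square of an approximate identity gives $\nu_\Omega\{\|t\|\le T\}\ll_\Omega T^d$.

### Local multipliers

Fix $\delta>0$, sufficiently small in terms of $n$. From now on
$$\varepsilon=T^{-1+\delta},\qquad \ell=\log T .$$
Let $\mathfrak a^\circ=\{t\in\mathfrak a:t_1>\dots>t_n,\ \text{all }t_j\ne0\}$. A function on $\mathfrak a^\circ$ is extended $W$-invariantly, and by zero to all other parameters. Call a multiplier *negligible* if it is $O_M((T+\|t\|)^{-M})$ for all $M$. Its $L^1(\nu_\Omega)$ and $L^2(\nu_\Omega)$ norms are then $O(T^{-\infty})$.

**Lemma 5.** Let $b\in C_c^\infty(\mathfrak a^\circ)$. For each $f$ below there is a smooth bi-$K$-invariant $h$, supported in $B_r$, such that $f-\hat h$ is negligible on $\Sigma$ and on $\mathfrak a$.

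1. $f=b(t/T)$, with $r=\varepsilon$.
2. $f=b(t/T)e^{i\langle t,Y_0\rangle}$ for fixed $Y_0$, with $r=O(1)$.
3. $f=b(t/T)\chi_t(s)$, with $r=O(1)$, uniformly for $\operatorname{Re}s=O(1/\ell)$ and $|s|\le T^{1/2}$. In this range $|\chi_t(s)|=(1+o(1))T^{-n\operatorname{Re}s}$ on the support of $f$.

*Proof.* Before symmetrizing, write $f(t)=\int\check f(Y)e^{i\langle t,Y\rangle}dY$. We claim that $\int_{\|Y\|\ge r/2}|\check f|=O(T^{-\infty})$. This is clear in cases 1 and 2.

In case 3, Stirling's formula gives the stated size of $\chi_t(s)$. It also gives $\partial_{t_j}\log\chi_t(s)=-i\ell+O(1)$, and derivatives of order $k\ge2$ that are $O(T^{1-k})$. The term $-i\ell$ disappears in directions tangent to $\mathfrak a$. So for $\|Y\|$ larger than a constant, integration by parts gives $\check f(Y)\ll_MT^{n-1}(T\|Y\|)^{-M}$. This proves the claim.

Let $\psi$ be smooth, supported in $\|Y\|\le1$, and equal to $1$ for $\|Y\|\le\frac12$. Put
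$$f^\flat(t)=\int\check f(Y)\psi(Y/r)e^{i\langle t,Y\rangle}dY,\qquad \hat h(t)=\sum_{w\in W}f^\flat(wt).$$
For real $t$ the claim gives $f^\flat-f=O(T^{-\infty})$. Also $f^\flat$ is the convolution of $f$ with the Fourier transform of $\psi(\cdot/r)$. Since $\varepsilon\le r\ll1$, it is negligible wherever $\operatorname{Im}t\ll1$ and $\operatorname{dist}(\operatorname{Re}t,\operatorname{supp}f)\gg T+\|t\|$. This covers real $t$ with $\|t\|/T$ large. It also covers non-real $t$ in the spectrum, since their real parts lie on a wall. ∎

Call a multiplier *local* if it is a finite sum of terms $\hat c_if_i$, where the $c_i$ are independent of $T$ and the $f_i$ are as in Lemma 5. If $f$ is local, then for each $\Omega$ there is $\Omega'\supset\Omega$ with $\|1_\Omega f(1-1_{\Omega'})\|_{\rm HS}=O(T^{-\infty})$. This follows from the support of the kernel.

If moreover $g\ll T^{O(1)}$ is supported on $\|t\|\ll T$, it follows that
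$$1_\Omega fg1_\Omega=(1_\Omega f)(1_{\Omega'}g1_{\Omega'})1_\Omega+\mathcal E, \tag{6}$$
where $\mathcal E$ has trace norm $O(T^{-\infty})$.

## 4. A truncated large sieve

For $\gamma\in G_{\mathbb Q}$ put $\operatorname{ht}\gamma=|\det A|$, where $A$ is a primitive integer matrix representing $\gamma$.

**Proposition 6.** Let $h$ be smooth, bi-$K$-invariant and supported in $B_\varepsilon$. Let $c$ be supported on $\operatorname{ht}\gamma\le\varepsilon^{-n/2-\eta}$, with $|c(\gamma)|\le \beta(\operatorname{ht}\gamma)^{-n/2}$. Then
$$\|1_\Omega\hat c\hat h1_\Omega\|_{\rm HS}^2\le\|h\|_2^2\big(C_0\|\hat c\|_2^2+O_\Omega(\beta^2\varepsilon^{\eta/2})\big),$$
where $C_0$ depends only on $n$, and not on $\Omega$.

*Proof.* The elements of $G$ having a representative $g$ with $\operatorname{tr}g^1>n-\frac12$ form a neighbourhood $\mathcal U$ of $1$. Partition the compact set $B_1$ into $C_0$ Borel sets $E_i$ with $E_iE_i^{-1}\subset\mathcal U$. By Cauchy–Schwarz, the square of the modulus of the kernel is at most
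$$C_0\sum_i\Big|\sum_\gamma c(\gamma)(h1_{E_i})(y^{-1}\gamma x)\Big|^2 .$$
Expand the square. Integrate $x$ and $y$ over a relatively compact lift of $\Omega$ inside a fundamental domain for $\Gamma\backslash G$. By unfolding, the diagonal terms give at most $C_0\|\hat c\|_2^2\|h\|_2^2$.

Consider a non-zero term with $\gamma\ne\gamma'$, and take primitive representatives $A,B$. Both $\gamma$ and $\gamma'$ lie in a compact subset of $G$. So $A\in\mathcal M(H)$ and $B\in\mathcal M(H')$ for dyadic $H,H'\le\varepsilon^{-1/2-\eta}$, with $C=C(\Omega)$. By symmetry assume $H'\le H$.

The element $y^{-1}AB^{-1}y$ lies in $\mathcal U\cap B_{2\varepsilon}$. After changing the sign of $A$ if necessary, the pair therefore occurs in Proposition 3. Normalize $|\det y|=1$, and let $\mathcal Q$ contain all $\tau yy^\top$ with $1\le\tau\le2$. The admissible $y$ then have measure $O(V(AB^{-1}))$.

For each $y$, the $x$-integral of $|h(y^{-1}\gamma x)h(y^{-1}\gamma'x)|$ is at most $\|h\|_2^2$. Also $|c(\gamma)c(\gamma')|\le\beta^2(HH')^{-N/2}$. Apply Proposition 3 to each of the $O(\log^2(2/\varepsilon))$ dyadic ranges. ∎

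## 5. From moments to cusp forms

Fix a non-zero $b\in C_c^\infty(\mathfrak a^\circ\cap\mathcal R)$ with $0\le b\le1$. Put
$$b_T=b(t/T),\qquad\mathcal W=\int b_T^2\,d\mu_\infty\asymp T^d,\qquad\|g\|_\Omega=\mathcal W^{-1/2}\|1_\Omega g1_\Omega\|_{\rm HS}.$$

**Lemma 7.** We have $\int b_T^2\,d\nu_\Omega=(\operatorname{vol}\Omega+o(1))\mathcal W$. Moreover, for each $\vartheta>0$ there is a function $0\le E\le1$ on the part of $\Sigma$ where $b_T\ne0$, with these properties:

- $E=1$ at non-cuspidal points;
- $b_TE$ is local;
- $\int b_T^2E^2d\nu_\Omega\le(\vartheta^2+o(1))\mathcal W$ for every $\Omega$.

*Proof.* Let $f=b(t/T)^2e^{i\langle t,Y_0\rangle}$, and fix $c$. We first show that
$$\int\hat cf\,d\nu_\Omega=\operatorname{vol}(\Omega)\,c(1)\int f\,d\mu_\infty+o(T^d). \tag{7}$$
Apply Lemma 5 and (5). Only a fixed finite set of $\gamma$ contributes. By spherical inversion, $h\ll T^d$, and $h(g)=o(T^d)$ for each $g\notin K$. For $\gamma\ne1$ we have $\Delta_\gamma\neq0$, so $x^{-1}\gamma x\notin K$ for almost all $x$. Dominated convergence gives (7), and hence the first assertion.

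Now follow [LV]. Order $t$ so that $t\in\mathfrak a^\circ$, and put $z_j=2^{-it_j}$ and $\alpha_j=\alpha_j(2)$. Define
$$\aleph(\alpha,z)=\prod_{\substack{I,J\subset\{1,\dots,n\}\\0<|I|=|J|<n}}\Big(\prod_{j\in J}\alpha_j-\prod_{j\in I}z_j\Big).$$
At a non-cuspidal point, the parameters of one isobaric summand give a vanishing factor.

Choose a constant $C$ exceeding $|\aleph|$ whenever $|\alpha_j|\le\sqrt2$ and $|z_j|=1$. Put $E=(1-|\aleph|^2/C^2)^q$ for a positive integer $q$. Since $\aleph$ is symmetric in $\alpha$, both $E$ and $E^2$ are finite sums of terms $\hat c\,e^{i\langle t,Y_0\rangle}$. So $b_TE$ is local, and (7) gives
$$\int b_T^2E^2d\nu_\Omega\le\Big(\sup_z\int E^2d\mu_2+o(1)\Big)\mathcal W .$$
For each $z$, the function $\aleph(\cdot,z)$ is non-zero $\mu_2$-almost everywhere. By Dini's theorem the supremum tends to $0$ as $q\to\infty$. Take $q$ large. ∎

**Proposition 8.** Let $P\ll T^{O(1)}$ be a measurable function on the part of $\Sigma$ where $b_T\neq 0$. Suppose that $m_1,m_2>0$ and
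$$\sup_\Omega\liminf_{T\to\infty}\frac1{\mathcal W}\Big|\int b_T^2P\,d\nu_\Omega\Big|\ge m_1,\qquad\sup_\Omega\limsup_{T\to\infty}\|b_TP\|_\Omega\le m_2 .$$
Then $b_TP\ne0$ for at least $(m_1^2/m_2^2-o(1))\mathcal W$ elements of $\mathcal F(T)$.

*Proof.* Let $Z=1_\Omega\,b_T^2(1-E)P\,1_\Omega$. The multiplier is supported on the cusp forms being counted, so their number is at least $\operatorname{rank}Z$.

Apply (6) with $g=b_TP$. Taking $f=b_T(1-E)$, which is bounded by $1$, gives $\|Z\|_{\rm HS}\le(m_2+o(1))\mathcal W^{1/2}$. Taking $f=b_TE$ gives
$$|\operatorname{tr}(1_\Omega b_T^2EP1_\Omega)|\le\|1_\Omega b_TE\|_{\rm HS}\|1_{\Omega'}b_TP1_{\Omega'}\|_{\rm HS}+o(1)\le(\vartheta m_2+o(1))\mathcal W.$$
For a suitable $\Omega$ we obtain $|\operatorname{tr}Z|\ge(m_1-\vartheta-\vartheta m_2-o(1))\mathcal W$. Use $|\operatorname{tr}Z|^2\le\operatorname{rank}(Z)\|Z\|_{\rm HS}^2$, and let $\vartheta\to0$. ∎

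## 6. Dirichlet polynomials

Put $u_m=(\log m)/\ell$. For smooth compactly supported functions $f,g$ on $[0,\infty)$ define
$$D[f]=\sum_m\frac{\lambda(m)}{\sqrt m}f(u_m),\qquad\tilde D[f]=\overline{D[\bar f]},\qquad M[g]=\sum_m\frac{\lambda^-(m)}{\sqrt m}g(u_m).$$
Let $J=2N+2$ and $\|f\|_*=\sum_{j\le J}\int_0^\infty|f^{(j)}|$.

When integrating against $\mu_{\rm fin}$, we restrict these sums to $m$ with all prime factors at most $T^{n+1}$. This changes nothing for functions supported in $[0,n+1]$. It also makes the sums absolutely convergent whenever $\|f\|_*$ and $\|g\|_*$ are finite.

The next lemma uses the Fourier treatment of sieve weights from [GT, Appendix D].

**Lemma 9.** We have $\|D[f]M[g]\|_2\ll\|f\|_*\|g\|_*$. For fixed $f,g$, we have $\int D[f]M[g]\,d\mu_{\rm fin}\to f(0)g(0)$ as $T\to\infty$.

*Proof.* Extend $f$ to $\mathbb R$ with comparable Sobolev norm. Then $f(u)=\int\check f(\xi)e^{-i\xi u}d\xi$ with $\check f(\xi)\ll\|f\|_*(1+|\xi|)^{-J}$. Do the same for $g$. We get
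$$D[f]M[g]=\iint\check f(\xi)\check g(\xi')\prod_{p\le T^{n+1}}Z_p\,d\xi\,d\xi',\qquad Z_p=\frac{L_p(\frac12+i\xi/\ell)}{L_p(\frac12+i\xi'/\ell)}.$$
Here $\log Z_p=\beta_1+\beta_2+O(p^{-3/2})$, where
$$\beta_k=\frac{p^{-ik\xi/\ell}-p^{-ik\xi'/\ell}}{kp^{k/2}}\sum_j\alpha_j(p)^k .$$
The measure $\mu_p$ is invariant under $\alpha\mapsto e^{2\pi i/n}\alpha$, and $n\ge3$. So $\beta_1$, $\beta_2$ and $\beta_1^2$ have mean zero. Hence
$$\int Z_p\,d\mu_p=1+O(p^{-3/2}),\qquad\int|Z_p|^2d\mu_p\le1+\frac Np\min\Big(4,\frac{(\xi-\xi')^2\log^2p}{\ell^2}\Big)+O(p^{-3/2}).$$
Split the primes at $\log p=\ell/(2+|\xi-\xi'|)$. Mertens' estimates give $\|\prod Z_p\|_2\ll(2+|\xi-\xi'|)^{2N}$. Minkowski's inequality proves the first assertion. The second follows by dominated convergence, since $Z_p\to1$ for fixed $p,\xi,\xi'$. ∎

Suppose $f$ is supported in $[0,a]$ and $g$ in $[0,\delta]$. Then $D[f]M[g]$ and $D[f]\overline{M[g]}$ each have the form $\hat c$, where
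$$c(\gamma)\ll T^{O(\delta)}\|f\|_*\|g\|_*(\operatorname{ht}\gamma)^{-n/2},\qquad c(\gamma)=0\ \text{ for }\operatorname{ht}\gamma>T^{a+n\delta}. \tag{8}$$
To see this, note that the coefficient of $\gamma$ in $D[f]$ is at most $\|f\|_\infty\sum_{q\ge1}(q^n\operatorname{ht}\gamma)^{-n/2}$. The coefficients of $M[g]$ and of its conjugate have $\ell^1$-norm $\ll T^{O(\delta)}\|g\|_\infty$ on $\Gamma\backslash G_{\mathbb Q}$. They are supported on elements which, along with their inverses, have height at most $T^{n\delta}$. Since height is submultiplicative, convolution gives (8).

**Corollary 10.** Let $f$ be supported in $[0,n/2+2\delta]$ and $g$ in $[0,\delta]$. Let $P$ be $D[f]M[g]$, $D[f]M[g]-1$ or $\tilde D[f]M[g]$. Then
$$\|b_TP\|_\Omega\le C_0^{1/2}\|P\|_2+o(1)(1+\|f\|_*\|g\|_*),$$
where $o(1)$ is uniform in $f$ and $g$.

*Proof.* In the last case pass to the adjoint operator. Now combine Lemma 5(1), (8) and Proposition 6. For small $\delta$ the support condition holds, and $T^{O(\delta)}\varepsilon^{\eta/2}\to0$. ∎

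Note that $|\tilde D[f]M[g]|=|D[\bar f]M[g]|$, so Lemma 9 bounds $\|P\|_2$ in the last case too.

## 7. The mollified moments

Fix a smooth function $F$ equal to $1$ on $(-\infty,\delta/2]$ and to $0$ on $[\delta,\infty)$. Put
$$\Phi(z)=-\int F'(u)e^{uz}du,\qquad f_{w,a}(u)=e^{-wu}F(u-a),\qquad L_w=L(\tfrac12+w/\ell).$$
Then $\Phi(0)=1$ and $\Phi(z)\ll_Me^{\delta\max(0,\operatorname{Re}z)}(1+|z|)^{-M}$.

**Lemma 11.** Let $w$ be bounded, and write $z=1+i\xi$. At all points of $\Sigma$ where $b_T\neq0$, the following hold uniformly, up to errors $O(T^{-\infty})$:
$$L_0=D[f_{0,n+\delta}], \tag{9}$$
$$L_w=D[f_{w,n/2}]+\frac1{2\pi}\int_{|\xi|\le T^{1/2}}\chi_t\Big(\frac{w-z}\ell\Big)e^{-nz/2}\Phi(-z)\,\tilde D[f_{z-w,\,n/2+\delta}]\,\frac{d\xi}z. \tag{10}$$

*Proof.* Mellin inversion gives
$$D[f_{w,a}]=\frac1{2\pi i}\int_{(3)}L(\tfrac12+w/\ell+s)\,T^{as}\Phi(\ell s)\frac{ds}s .$$
Move the contour to $\operatorname{Re}s=-3$. The residue at $0$ is $L_w$. Any poles of $L$ are simple and lie at heights $\asymp T$, so they contribute $O(T^{-\infty})$. The functional equation then gives
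$$L_w=D[f_{w,a}]+\sum_m\frac{\overline{\lambda(m)}}{\sqrt m}Y(u_m)+O(T^{-\infty}),$$
where, for any $\sigma>0$,
$$Y(u)=-\frac1{2\pi i}\int_{(-\sigma)}\chi_t(s+w/\ell)\,e^{wu}T^{(a+u)s}\Phi(\ell s)\frac{ds}s .$$
For fixed $\sigma\ge1$, Stirling's formula gives $Y(u)\ll_\sigma e^{|w|u}T^{\sigma(n-a-u)}$. So the terms with $u_m\ge n-a+\delta$ contribute $O(T^{-\infty})$ in total. Taking $a=n+\delta$ proves (9).

For $a=n/2$ the same bound lets us insert the factor $F(u_m-n/2-\delta)$. Then take $\sigma=1/\ell$ and substitute $s=-z/\ell$. The decay of $\Phi$ lets us discard $|\xi|>T^{1/2}$. This proves (10). ∎

For fixed $R\ge0$ our mollifier is
$$M_R=M[f_{R,0}].$$

**Proposition 12 (first moment).** We have $\int b_T^2L_0M_0\,d\nu_\Omega=(\operatorname{vol}\Omega+o(1))\mathcal W$.

*Proof.* Use (9), and write $D[f_{0,n+\delta}]M_0=\hat c$. Apply Lemma 5(1) to $b^2$, and then apply (5). We have $h(1)=\mathcal W+o(1)$ and $h\ll T^d$. Lemma 9 gives $c(1)\to1$. So $\gamma=1$ gives the main term.

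By (8), the other terms contribute
$$\ll T^{d+O(\delta)}\sum_{\substack{H\le T^{1+2\delta}\\ \text{dyadic}}}H^{-N/2}\sum_{\substack{A\in\mathcal M(H)\\ \text{non-scalar}}}V(A).$$
Apply Lemma 4. For $H\le T^{1/N}$ the summand is $\ll H^{N/2+2}\varepsilon\ll T^{-1/4}$. For larger $H$ we use $d-N/2=n/2-1\ge\frac12$. The summand is then
$$\ll H^{N/2-d}+H^{N/2}\varepsilon^d\ll T^{-1/(2N)}+T^{-1/2+O(\delta)}.$$
For small $\delta$ the total is $o(T^d)$. ∎

**Proposition 13 (second moment).** There is $C\ge1$, depending only on $n$, such that the following hold for every $b$, $\Omega$ and fixed $R$.

(a) If $R\ge0$, then $\|b_TL_wM_R\|_\Omega\le Ce^{CR}+o(1)$, uniformly for $|w|\le2R$.

(b) If $R\ge1$, then $\|b_T(L_RM_R-1)\|_\Omega\le Ce^{-\delta R/4}+o(1)$.

*Proof.* Here implied constants depend only on $n$, while $o(1)$ terms may depend on $b,\Omega,R$. Multiply (10) by $b_TM_R$.

*The integral.* Choose $b'\in C_c^\infty(\mathfrak a^\circ)$ with $0\le b'\le1$ and $b'=1$ on $\operatorname{supp}b$. By Lemma 5(3), the multiplier $b'(t/T)\chi_t((w-z)/\ell)$ is local, uniformly in $w$ and $\xi$. For large $T$ it is $O(e^{-n\operatorname{Re}w})$. By (6) we may remove it at the cost of this factor and of enlarging $\Omega$.

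Next, $\|f_{R,0}\|_*\ll(1+R)^J$ and
$$\|f_{z-w,\,n/2+\delta}\|_*\ll(R+|z|)^Je^{(n/2+2\delta)\max(0,\operatorname{Re}w)}.$$
Apply Corollary 10 and Lemma 9, and integrate using the rapid decay of $\Phi(-z)$. The contribution of the integral to $\|\cdot\|_\Omega$ is
$$\ll(1+R)^{2J}\exp\big(-n\operatorname{Re}w+(n/2+2\delta)\max(0,\operatorname{Re}w)\big)+o(1).$$
This is acceptable in (a). For $w=R$ it is $O(e^{-R})+o(1)$, which is acceptable in (b).

*The first term.* For (a), apply Corollary 10 and Lemma 9, using $\|f_{w,n/2}\|_*\ll e^{O(R)}$.

For (b), put $e_R(u)=e^{-Ru}$. On the support of $\mu_{\rm fin}$, the sums $D[e_R]$ and $M[e_R]$ are reciprocal finite Euler products. So there we have
$$D[f_{R,n/2}]M_R-1=D[f_{R,n/2}-e_R]\,M_R+D[e_R]\,M[f_{R,0}-e_R].$$
Both differences vanish on $[0,\delta/2]$, so their $\|\cdot\|_*$-norms are $O(R^Je^{-\delta R/2})$. By Lemma 9, the left side has $L^2(\mu_{\rm fin})$-norm $O(R^{2J}e^{-\delta R/2})$. Corollary 10 completes the proof. ∎

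## 8. Proofs of the theorems

By Weyl's law, we can choose $b$ so that $\lim_{T\to\infty}\mathcal W/\#\mathcal F(T)$ is as close to $1$ as we wish. The constant $C$ of Proposition 13 does not depend on this choice.

**Proof of Theorem 1.** Apply Proposition 8 to $P=L_0M_0$. By Propositions 12 and 13(a), we may take $m_1=1$ and $m_2=C$. Since $P\ne0$ implies $L(\frac12,\pi)\ne0$, the theorem holds with $c_n=C^{-2}$. ∎

**Proof of Theorem 2.** We may assume $r$ is large in terms of $n$. Put $R=r/(2C)\ge1$ and
$$P=M_R\sum_{j<r}\frac{L^{(j)}(\frac12)}{j!}\Big(\frac R\ell\Big)^j .$$
Then $P=0$ whenever $L$ vanishes to order at least $r$ at $\frac12$. Cauchy's formula for the Taylor remainder gives
$$L_RM_R-P=\frac1{2\pi i}\oint_{|w|=2R}L_wM_R\Big(\frac Rw\Big)^r\frac{dw}{w-R}.$$
By Proposition 13, for every $\Omega$,
$$\|b_T(P-1)\|_\Omega\le\beta+o(1),\qquad\beta:=Ce^{-\delta r/(8C)}+2C(\sqrt e/2)^r<1 .$$
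Lemma 7 gives $\|b_T1_\Omega\|_{\rm HS}^2\le(1+o(1))\mathcal W$. Hence $\|b_TP\|_\Omega\le1+\beta+o(1)$.

Also, (6) with $f=b_T$ and $g=b_T(P-1)$ gives
$$\Big|\int b_T^2(P-1)\,d\nu_\Omega\Big|\le(\beta+o(1))\mathcal W .$$
Together with the first assertion of Lemma 7, this shows that Proposition 8 applies with $m_1=1-\beta$ and $m_2=1+\beta$. So the forms with order of vanishing less than $r$ have lower density at least
$$\Big(\frac{1-\beta}{1+\beta}\Big)^2\ge1-4\beta .$$
Since $\beta$ decays exponentially in $r$, the theorem follows. ∎
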